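\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\X}{\mathcal X}
\newcommand{\tX}{\widetilde X}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}

\title[Galois sections in characteristic $p$]{Galois sections of curves over the function field of a surface in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a family of projective hyperbolic curves with two moduli over a surface over a finite field. We prove that every Galois section of the generic fibre is unramified and specializes to a rational point in each closed fibre. We deduce Grothendieck's section conjecture for the generic fibre whenever the total space satisfies the Tate conjecture for divisors, for instance for the generic member of a net of plane curves. The points are found in the stable reductions of wild covers, and are joined by algebraic curves by means of crystalline companions.
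\end{abstract}
\maketitle

\section*{Introduction}

A continuous section of a fibre bundle splits the induced map of fundamental groups. In the same way, a rational point of a geometrically connected variety $X$ over a field $K$ splits the exact sequence
\[1\to\pi_1(X_{\bar K})\to\pi_1(X)\to G_K\to1.\]
A splitting, taken up to conjugation by $\pi_1(X_{\bar K})$, is called a \emph{Galois section}. A.~Grothendieck conjectured that every Galois section comes from a unique point when $X$ is a projective curve of genus at least $2$ and $K$ is finitely generated over $\Q$ \cite{Gr}.

Over fields of positive transcendence degree, M.~Sa\"idi \cite{Sa} and G.~Bresciani \cite{Br1} reduced the conjecture to number fields, assuming respectively a finiteness property of Tate--Shafarevich groups and the Bombieri--Lang conjecture. M.~Luo and T.~Watanabe proved it for generic pointed curves \cite{LW}. A proof of the $p$-adic analogue has been announced in \cite{OA}; we do not use it. All these results are in characteristic zero.

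In characteristic $p$ the conjecture needs two corrections. The fundamental group ignores purely inseparable extensions, so one must use points over the perfect closure $K^{\perf}$. Constant curves must be excluded, because a curve over a finite field always has sections. This article treats the corrected conjecture when $K$ has transcendence degree $2$ over $\F_p$ and $X$ has \emph{two moduli}, that is, $X_{\bar K}$ is not defined over a subfield of transcendence degree $1$. Such a curve is the generic fibre of a family as in the following statement.

\begin{thm}[th.~\ref{local}]\label{A}
Let $B$ be a smooth connected surface over a finite field, with function field $K$. Let $\X\to B$ be a smooth projective family of curves of genus $g\ge2$ whose moduli map is quasi-finite, and let $s$ be a Galois section of its generic fibre $X$.
\begin{enumerate}
\item $s$ induces a section $\pi_1(B)\to\pi_1(\X)$.
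\item At each closed point $b\in B$, this section comes from a unique rational point $x_b$ of the fibre.
\item Each closed point lies on an irreducible curve $Z\subset B$ over which the section comes from a point of $\X(\kappa(Z)^{\perf})$.
\end{enumerate}
\end{thm}

\begin{thm}[th.~\ref{main}]\label{B}
If moreover $\X$ satisfies the Tate conjecture for divisors, then $X(K^{\perf})$ maps bijectively onto the set of Galois sections of $X$.
\end{thm}

The Tate conjecture for divisors is a birational property of smooth varieties, and it holds for those dominated by a product of curves and abelian varieties \cite[\S5]{Tat}. Consider for example a net of curves with two moduli on a rational or abelian surface. The total space is birational to the product of the surface with a line, so the section conjecture holds unconditionally for the generic member. Rational base points of the net are rational points of that curve. Another example is $y^3=x(x-1)(x-a)(x-b)$ over $\F_p(a,b)$, for $p\neq3$.

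Theorem \ref{A} is unconditional. We have not been able to remove the Tate conjecture from theorem \ref{B} in general, and we prove nothing over global function fields.

\medskip

Let us describe the proof. Blow up a closed point $b$ of the base. We find an Artin--Schreier cover of an \'etale cover of $X$ whose stable reduction along an exceptional curve has nodes which move on the fixed curve $X_b$. By a degree computation, the section has to meet one of them, and this produces a point of $X_b$. The computation is modelled on Bresciani's treatment of $t$-birational sections \cite{Br2}. Locating nodes at the zeros of a differential form is a technique from resolution of nonsingularities \cite{Le2}.

We then pull back by $s$ a local system of Kodaira--Parshin type. Its Newton polygons are those of the original local system at the points just found. The pullback has a crystalline companion, so these polygons jump along curves of $B$. Over such a curve the points lie on a fixed divisor of $\X$, and are therefore algebraic. The Tate conjecture is used only to pass from these curves to $B$.

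\medskip

Section 1 contains two results on dual graphs of covers. Section 2 constructs covers which stop being ordinary at a prescribed point. The theorems are proved in section 3.

\section{Covers and dual graphs}

\subsection{Conventions}
We write $k=\overline{\F}_p$, and $\ell$ is a prime different from $p$. Galois groups act on algebraic closures. Curves are smooth, projective and geometrically connected of genus at least $2$, except for base curves and curves lying in another variety. A variety is \emph{constant} if it is geometrically defined over $k$. A curve dominated by a constant curve is constant. An abelian variety is \emph{traceless} if, geometrically, it has no nonzero constant isogeny factor.

We use the following facts on stable reduction in residue characteristic $p$.
\begin{itemize}
\item[(a)] A finite morphism of curves extends to the stable models \cite[prop.~4.4]{LL}.
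\item[(b)] Galois \'etale covers of degree prime to $p$ correspond to Kummer \'etale covers of the special fibre (\cite{Ki}, \cite[\S\S1--2]{Le1}). The dualizing sheaf pulls back to the dualizing sheaf, and ramification of index $e$ at a node divides the length of the edge by $e$.
\item[(c)] A Galois $\ell$-cover of a component, branched only at nodes, is dominated by a component of the stable reduction of an \'etale $\ell$-cover \cite[\S2]{Mo}.
\end{itemize}

The next lemma is the usual weight argument (cf.~\cite{Na}).

\begin{lem}\label{weights}
Let $Y$ be a curve over a finitely generated field $\kappa$. Let $\Delta$ be its geometric fundamental group or the pro-$\ell$ quotient of it, and let $\Pi$ be the corresponding extension of $G_\kappa$. Let $N\subset\Pi$ be a closed subgroup whose image contains an open subgroup of an $\ell$-Sylow subgroup of $G_\kappa$. Then every $N$-equivariant homomorphism $\Z_\ell(1)\to\Delta$ is trivial.
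\end{lem}
\begin{proof}
A nontrivial image lies in an open subgroup $H$ and survives in its pro-$\ell$ abelianization, which is the Tate module of a Jacobian. An open subgroup of $N$ normalizes $H$. This Tate module would then contain $\Z_\ell(1)$ over a finite extension of $\kappa$, contrary to Weil's theorem.
\end{proof}

Thus, for a Galois section of a curve with good reduction at a divisor, the inertia group has pro-$p$ image in the fundamental group of the special fibre: apply the lemma to the normalizer of a Sylow subgroup of inertia. By the same argument and purity, if $A$ is an abelian scheme over a smooth variety $U$ over a finite field, then $H^1(\kappa(U),T_\ell A)=H^1(U,T_\ell A)$.

\subsection{Fixed points}
Let $F$ be a discretely valued field of characteristic $p$ with finitely generated residue field $\kappa$. Extend the valuation to $\bar F$, and let $S$ be an $\ell$-Sylow subgroup of the decomposition group. Let $X$ be a curve over $F$ with good reduction $X_0$.

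A Galois extension $\Omega$ of $\bar F(X)$ is \emph{$\ell$-closed} if it contains the unramified $\Z/\ell$-extensions of its finite subextensions. Let $X_\Omega$ be the special fibre of the normalization of the smooth model in $\Omega$. At a generic point of $X_\Omega$, the separable closure of $\bar\kappa(X_0)$ in the residue field will be called the \emph{residual extension}. It is Galois, and it is $\ell$-closed if $\Omega$ is, by (c).

The first assertion below is a variant of a theorem of Pop and Stix \cite{PSt}.

\begin{prop}\label{fixed}
Let $S$ act continuously on an $\ell$-closed extension $\Omega$, extending its action on $\bar F(X)$.
\begin{enumerate}
\item $S$ fixes a point of $X_\Omega$.
\item If $\kappa$ is finite and $S$ fixes a generic point but no closed point, then the inertia subgroup of $S$ acts trivially on the residual extension.
\end{enumerate}
\end{prop}
\begin{proof}
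(1) The field $\Omega$ is a union of $S$-stable finite Galois extensions $\bar F(Y)$. By (a) and compactness of the constructible topology, it suffices to show that $S$ fixes a vertex or an edge of the dual graph $\Gamma$ of $Y$.

Let $\mathcal T$ be the universal pro-$\ell$ cover of the barycentric subdivision of $\Gamma$, with group $\Phi$. The corresponding covers of $Y$ lie in $\Omega$, so $S$ acts on $\mathcal T$. The kernel $S_0$ of the action on $\Gamma$ acts through a homomorphism $\rho:S_0\to\Phi$. If $\rho$ is trivial we are done, since a finite $\ell$-group acting on a pro-$\ell$ tree fixes a vertex \cite{ZM}.

Suppose $\rho$ is nontrivial. After replacing $\Phi$ by an open subgroup containing $\rho(S_0)$, and $Y$ by the corresponding cover, the induced map $\psi:S_0\to H_1(\Gamma,\Z_\ell)$ is nonzero. It remains nonzero on open subgroups. So we may assume that the action of $S_0$ on $Y$ comes from a model with a rational point and split semistable reduction. Comparison with this point gives a cocycle $c:S_0\to V=V_\ell J_Y$ lifting $\psi$.

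Let $W_{-2}\subset W_{-1}\subset V$ be the toric and fixed parts, and let $\iota$ generate the inertia subgroup of $S_0$. By nondegeneracy of the monodromy pairing, $N=\iota-1$ maps $V/W_{-1}=H_1(\Gamma,\Q_\ell)$ isomorphically onto $W_{-2}$. Let $\varepsilon$ be the cyclotomic character. The relation $\gamma\iota\gamma^{-1}=\iota^{\varepsilon(\gamma)}$ gives first $\psi(\iota)=0$, and then
\[(\gamma-\varepsilon(\gamma))\,c(\iota)=\varepsilon(\gamma)\,N\psi(\gamma).\]
As $W_{-1}/W_{-2}$ has weight $-1$, we get $c(\iota)\in W_{-2}$. The left side then vanishes, so $\psi=0$, a contradiction.

(2) Suppose the inertia subgroup $I$ acts nontrivially. Let $k(Y)$ be an $S$-stable finite Galois subextension of the residual extension on which $I$ acts nontrivially, and let $\Omega_Y$ be its maximal unramified pro-$\ell$ extension. By lemma \ref{weights}, $I$ acts on $\Omega_Y$ through a finite cyclic group. Let $\sigma$ be an element of order $\ell$ of this group.

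The element $\sigma$ has a fixed point on each $\sigma$-stable finite level $Y'$ of $\Omega_Y$. Otherwise it would be a torsion element of the pro-$\ell$ fundamental group of $Y'/\sigma$. So $\sigma$ fixes a place of $\Omega_Y$.

This place is unique. Indeed, suppose two fixed places have distinct images $x,x'\in Y'$. After pulling back an \'etale $\Z/\ell$-cover of $Y'/\sigma$, we may assume that there is a third fixed point $x''$. There is a $\Z/\ell$-cover of $Y'/\sigma$ branched exactly at $x$ and $x''$, and it lies in $\Omega_Y$ by Abhyankar's lemma. Then $\sigma$ acts on it nontrivially, as an inertia generator at $x$, and trivially, as an inertia generator at $x'$.

Since $S$ normalizes $\langle\sigma\rangle$, it fixes the unique place. Hence $S$ has a nonempty finite set of fixed closed points on each $Y$. In the limit it fixes a closed point of $X_\Omega$, a contradiction.
\end{proof}

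\subsection{Separation of points}

\begin{prop}\label{separate}
Let $X$ be a nonconstant curve over the algebraic closure of a finitely generated field of characteristic $p$. For two distinct closed points $y,y'$ of its universal cover, there is a finite level $Y$ such that $y-y'$ is not torsion in $J_Y$.
\end{prop}
\begin{proof}
Replace $X$ by a level at which $y\ne y'$. From now on we only use covers of degree prime to $p$, so by specialization we may assume that the base is a complete curve over $k$. We normalize intersection numbers and lengths of edges so that they are invariant under base change.

The number $\omega\cdot y$ is positive \cite{Sz}, and it is the same on all covers by (b). If $y-y'$ is torsion on $Y$, its N\'eron--Tate height vanishes. By adjunction on a regular semistable model, this reads
\[\omega\cdot y+\omega\cdot y'+2\,y\cdot y'=\sum_t r_t(y,y'),\]
where $r_t$ is the effective resistance in the dual graph at the bad place $t$. The resistance is at most the distance, so it suffices to make the sum of the distances small.

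After passing to the maximal abelian cover of exponent $\ell$, no dual graph has a separating edge. Consider now the covers defined by the nontrivial characters $\chi$ of large prime order $r$, and fix $t$.
\begin{itemize}
\item If $\chi$ is ramified at every node, all distances are $O(1/r)$. This fails for a proportion $O(1/r)$ of the characters.
\item If $\chi$ is nontrivial on some vertex group, that vertex has a single preimage and all distances are $O(1)$. The vertex groups span a subspace of dimension at least $2$ in $H_1(X,\Z/r)$, so this fails for a proportion $O(1/r^2)$.
\item In every case the distances are $O(r)$.
\end{itemize}
The average over $\chi$ of the sum of the distances is therefore $O(1/r)$.
\end{proof}

\section{Variation of Newton polygons}

\subsection{Theta divisors}
Let $C$ be a curve of genus $g$. Raynaud's theta divisor $\Theta\subset J_C$ is algebraically equivalent to $p-1$ times the principal polarization. It is stable under automorphisms and is a relative divisor in families \cite{Ra1}. It lies in fact on the Frobenius twist of $J_C$, which we omit from the notation.

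A nontrivial line bundle $L$ of order prime to $p$ is \emph{ordinary} if Frobenius is bijective on the sum of the spaces $H^1(C,L^{p^i})$. This holds if and only if no $L^{p^i}$ lies on $\Theta$. We need three results on torsion points.
\begin{itemize}
\item[(d)] A proper closed subset of a $g$-dimensional abelian variety contains $O(r^{2g-2})$ points of prime order $r$ \cite[\S4.3]{Ra1}.
\item[(e)] If an irreducible subvariety of an abelian variety over $k$ lies in no translate of a proper abelian subvariety, its points of order prime to $p$ are Zariski dense \cite{AI,Po}.
\item[(f)] If an irreducible subvariety $V$ of an abelian variety $J$ has dense torsion, then $V/\mathrm{Stab}(V)$ is a translate of the image of a constant subvariety under a homomorphism from a constant abelian variety to $J/\mathrm{Stab}(V)$ \cite{PR}.
\end{itemize}
In (f), $V$ is therefore either stable under every traceless subvariety of $J$, or contained in a torsion translate of a proper abelian subvariety.

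A property holds for \emph{almost all cyclic covers} if it holds for the covers defined by all but $O(r^{2g-1})$ points of $J_C[r]$, as the prime $r$ tends to infinity. By (d), almost all cyclic covers have an ordinary Prym variety. An ordinary abelian variety which is isogenous to a constant one is constant, since the finite subgroup schemes of an ordinary constant abelian variety are constant.

\begin{lem}\label{prym}
Let $C$ be a nonconstant curve over the function field of a $k$-curve. For large $r$, an ordinary Prym variety $P$ of a cyclic cover $Y\to C$ of degree $r$ has a nonzero traceless subvariety.
\end{lem}
\begin{proof}
Let $\lambda$ be the normalized degree of the Hodge bundle. Noether's formula is $12\lambda=\omega^2+\delta$, where $\delta\geq0$ counts the nodes. It gives
\[12\lambda_P=12(\lambda_Y-\lambda_C)\ge(r-1)\,\omega_C^2-\delta_C.\]
Since $\omega_C^2>0$ \cite{Sz}, $P$ is not constant for large $r$.
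\end{proof}

A \emph{deformation} of a curve over $k$ will be a family over a pointed smooth $k$-curve, with that curve as special fibre. Covers and torsion points of order prime to $p$ are transported to the generic fibre over the strict localization. The following proposition refines the method of Raynaud, Pop--Sa\"idi and Tamagawa \cite{Ra2,PSa,Tam2}.

\begin{prop}\label{drop}
Let $C$ be a curve over $k$, and let $Y\to C$ be a cyclic \'etale cover of sufficiently large prime degree $r$, with group $\langle\zeta\rangle$. Let $A\neq0$ be a $\zeta$-stable abelian subvariety of its Prym variety. Consider finitely many deformations of $C$, in each of which $A$ lies in the specialization of a traceless subvariety of $J_Y$.

Then there is a line bundle $L$ on $Y$, of order prime to $p$ and not fixed by $\zeta$, which is not ordinary but becomes ordinary on the generic fibre of each deformation.
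\end{prop}
\begin{proof}
Since $\Theta\subset J=J_Y$ is ample, it has a component $\Theta_0$ which is not stable under $A$. We first show that $\Theta_0$ is $\zeta$-stable.

Otherwise it has $r$ conjugates, so $\Theta_0\cdot Y\le(p-1)g_C$. The divisor $\Theta_0$ comes from an ample divisor on $Q=J/\mathrm{Stab}(\Theta_0)^0$. Hence $Y\to Q$ factors through a map of bounded degree onto a curve of bounded genus, with bounds independent of $r$. The conjugates of its function field generate a $\zeta$-stable subfield of $k(Y)$. A bounded number of them suffices, so this subfield has bounded genus by Castelnuovo's inequality. For large $r$, $\zeta$ acts trivially on its Jacobian. Then $J\to Q$ kills the Prym variety, contrary to the choice of $\Theta_0$.

It follows that $\Z[\mu_r]$ acts on the nonzero image of $A$ in $Q$, which has dimension at least $2$. So $\Theta_0$ is not stable under any abelian subvariety $A'\subset A$ of codimension one. In particular it is not a translate of an abelian subvariety.

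The divisor $\Theta_0$ dominates $J/A$, whereas for each such $A'$ the set $\{x:x+A'\subset\Theta_0\}$ does not, for dimension reasons. There are finitely many $A'$ of bounded degree. Thus, for $\tau$ in a dense open subset of $J$, no component of $\Theta_0\cap(\tau+A)$ is a translate of an abelian subvariety. If $\tau$ has order prime to $p$, the points of order prime to $p$ are dense in this intersection by (e).

Now apply (f) to the closure of the prime-to-$p$ torsion of $\Theta$ in each deformation. The line bundles which are generically not ordinary lie in the union of
\begin{itemize}
\item finitely many torsion translates of proper abelian subvarieties, and
\item the $p$-power multiples of the prime-to-$p$ torsion points of a proper closed subset stable under all traceless subvarieties.
\end{itemize}
Let $T$ be the set of points of order prime to $p$ which are not of the second kind in any deformation. It is stable under the prime-to-$p$ torsion of $A$. By (d) it contains all but $O(n^{2g_Y-1})$ points of prime order $n$, so it is dense in $J$. Hence $T\cap\Theta_0$ is dense in $\Theta_0$. Choose $L$ in this set, outside the specializations of the above translates and outside $J^\zeta$.
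\end{proof}

\subsection{Kodaira--Parshin families}\label{KP}
Let $\X$ be a smooth family of curves over a strictly local ring with residue field $k$. Choose a cyclic \'etale cover $\X_1\to\X$ with generator $\sigma\ne1$. For a suitable connected \'etale cover $f:\X_2\to\X_1$, the difference of the graphs of $f$ and $\sigma f$ has trivial class in $H^2(\X_2\times\X_1,\mu_\ell)$. It therefore defines a $\mu_\ell$-cover
\[\mathcal C\to\X_2\times\X_1\]
branched along the two graphs. Both projections of $\mathcal C$ are smooth. We denote the special fibres of the $\X_i$ by $X_i$.

\begin{lem}\label{traceless}
Let $C$ be the fibre of $\mathcal C$ at the generic point of $X_2$. Almost all cyclic covers of $C$ have a traceless Prym variety.
\end{lem}
\begin{proof}
Let $R$ be the reduced ramification divisor, which has degree $2$ on $C$. Since $2(\ell-1)<g_C$, by (d) we may restrict to those $L\in J_C[r]$ such that the Prym variety $P$ is ordinary, $L$ does not come from $X_1$, and $H^0(C,L^i((\ell-1)R))=0$ for $0<i<r$.

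If $P$ is not traceless, there is a smooth surjection $P\to A_0\neq0$ with $A_0$ constant. Over a connected \'etale cover $X_3\to X_2$, the cyclic cover extends to a smooth family $q_3:\Sigma\to X_3$ and the surjection is defined. Pull back invariant forms of $A_0$ by $y\mapsto y-\zeta y$. We obtain a nonzero form $\alpha\in H^0(\Sigma,\Omega^1)$ on which $\zeta$ acts by a nontrivial character.

The other projection $q_1:\Sigma\to X_1$ is smooth, with relative cotangent bundle $q_3^*\Omega^1_{X_3}((\ell-1)R)$. The image of $\alpha$ in this bundle is zero by our assumption on $L$. So $\alpha$ comes from the Stein factorization $X_1'$ of $q_1$, which is \'etale over $X_1$, and $\zeta$ acts nontrivially on $X_1'$. The totally ramified map $C\to X_1$ factors through $X_1'/\zeta$, so $X_1'/\zeta=X_1$. Then $L$ comes from $X_1$, a contradiction.
\end{proof}

\subsection{Jump loci}
The next lemma is a variant of purity for Newton polygons which allows an alteration of the base. We refer to \cite{Ke1} for the specialization theorem, the slope filtration, and the full faithfulness of restriction to a dense open subset.

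\begin{lem}\label{jump}
Let $\pi:B'\to B$ be an alteration of surfaces over a finite field, with $B'$ smooth. Let $M$ be a convergent $F$-isocrystal on $B'$ with nonnegative slopes. Write $u(c)$ for the multiplicity of the slope $0$ at $c$, and $u$ for its generic value. If $u(c)<u$, the locus where the multiplicity drops contains a curve which meets $\pi^{-1}(\pi(c))$ and is not contracted by $\pi$.
\end{lem}
\begin{proof}
After blowing up, $D=\pi^{-1}(\pi(c))$ is a strict normal crossings divisor, with negative definite intersection form. If the assertion fails, we can shrink $B$ so that the multiplicity is $u$ outside $D$. The slope $0$ part $N\subset\wedge^uM$ on $B'\setminus D$ has rank one and corresponds to a character of $\pi_1(B'\setminus D)$. A power of this character has values in a free $\Z_p$-module.

Every character $\rho:\pi_1(B'\setminus D)\to\Z_p$ is unramified. Indeed, let $R_n=\sum m_iD_i$ be the Swan divisor of $\rho$ modulo $p^n$. If $m_i>0$, the refined Swan conductor is a nonzero section of $\Omega^1(\log D)(R_n)|_{D_i}$ \cite[\S7]{Ka}. So $R_n\cdot D_i\ge-a$ for a constant $a$, whence $R_n^2\ge-a\sum m_i$. By negative definiteness, $R_n$ is bounded. As $R_{n+1}\ge pR_n$, it is zero.

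Thus a power $N^{\otimes m}$ extends to a unit-root $F$-isocrystal on $B'$. Its inclusion into $(\wedge^uM)^{\otimes m}$ extends by full faithfulness. This gives $u(c)=u$, a contradiction.
\end{proof}

\section{Specialization of Galois sections}

We keep the notation of theorem \ref{A}. Through $s$, the group $G_K$ acts on a universal cover $\tX$ of $X_{\bar K}$. Let $\bar B$ be the normalization of $B$ in $\bar K$. For $\bar z\in\bar B$, consider the levels of $\tX$ which extend to \'etale covers of $\X$ over the local ring at $\bar z$. Their special fibres form a universal cover $\tX_{\bar z}$ of $X_{\bar z}$, on which the stabilizer $D_{\bar z}\subset G_K$ acts.

\begin{dfn}
Let $Z$ be $B$ or an irreducible curve in $B$, and let $\bar z\in\bar B$ lie over its generic point. The section is \emph{geometric along $Z$} if $D_{\bar z}$ fixes a closed point of $\tX_{\bar z}$.

Let $\bar b\in\bar B$ be closed. A closed point $\tilde x\in\tX_{\bar b}$ is \emph{$\ell$-marked} if there are a valuation $v$ of $\bar K$ centred at $\bar b$, with residue field $k$, and an element $\varphi\in G_K$ which fixes $v$ and $\tilde x$, generates a pro-$\ell$ group, and acts nontrivially on $k$.
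\end{dfn}

If $D_{\bar z}$ fixes $\tilde y$, the image of $\tilde y$ lies in $\X(\kappa(Z)^{\perf})$ and the inertia group of $\bar z$ acts trivially on $\tX_{\bar z}$. Moreover, the specializations of $\tilde y$ at closed points are $\ell$-marked for every $\ell$.

\subsection{Existence of marked points}
Fix a closed point $\bar b\in\bar B$ over $b$. Let $R$ be the strict localization of $B$ at $\bar b$, and $R^+$ its integral closure in $\bar K$. For a Galois \'etale cover $\mathcal Y\to\X_R$ of degree prime to $p$, put $H=H^1(\mathcal Y,\mathcal O)\otimes R^+$. A nonzero class $\chi\in H^1(Y_{\bar K},\F_p)$ is a Frobenius-fixed vector of $H\otimes\bar K$.

Let $w$ be a valuation centred at $\bar b$. We can write $\chi=u/a$, where $u$ is integral at $w$ with nonzero reduction $\bar u$. Then $F(u)=a^{p-1}u$.

\begin{prop}\label{moving}
There are $\mathcal Y$, $\chi$ and a divisorial valuation $w$ centred at $\bar b$ such that $w(a)>0$ and the line spanned by $\bar u$ is not defined over $k$.
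\end{prop}
\begin{proof}
If $w(a)=0$, the line is defined over $k$. So if the proposition fails, the line is defined over $k$ for all choices. By Zariski's main theorem, the rational map to $\mathbf P(H)$ given by each $\chi$ is then regular. Thus $\chi=u/a$ with $u\in H$ primitive and $a\in R^+$. Call $\chi$ \emph{special} if $a$ is not a unit and $\bar u$ is not an eigenvector of $\mathrm{Gal}(\mathcal Y/\X)$. This property is preserved by pullback to larger covers.

Let $u/a$ and $u'/a'$ be special classes on a common cover. After applying a deck transformation to the second, $\bar u$ and $\bar u'$ are independent. Their sum $(a'u+au')/aa'$ is a multiple of a primitive vector, so one of $a,a'$ divides the other. In particular $a$ generates the same ideal as each of its finitely many conjugates over $R$. Its zero locus is therefore the preimage of a nonempty divisor $D_\chi\subset\operatorname{Spec}R$. These divisors are totally ordered by inclusion.

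Let $Z\subset\operatorname{Spec}R$ be any irreducible curve. The family is nonconstant along $Z$. Lemma \ref{prym} and proposition \ref{drop} give a line bundle $L$ on a cyclic cover, not fixed by $\zeta$, which is ordinary at the generic point of $Z$ and not ordinary at $\bar b$. Choose $\mathcal Y$ trivializing $L$, and let $H_L\subset H$ be the summand formed by the cohomology of the $L^{p^i}$.

For each nonzero Frobenius-fixed vector of $H_L\otimes\bar K$, the element $a$ is a unit above the generic point of $Z$. For at least one of them $a$ is not a unit at $\bar b$, since otherwise Frobenius would be bijective on $H_L\otimes k$. This class is special: if $\bar u$ were an eigenvector, some $L^{p^i}$ would be fixed by $\zeta$.

So special classes exist, and no $Z$ lies in all the $D_\chi$. This is absurd, because a $D_\chi$ with the fewest components lies in all the others.
\end{proof}

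\begin{thm}\label{marked}
For every closed point $\bar b\in\bar B$, there is an $\ell$-marked point in $\tX_{\bar b}$.
\end{thm}
\begin{proof}
Assume there is none, and take $\mathcal Y,\chi,w$ as in proposition \ref{moving}. The residue field $\kappa$ of $K$ at $w$ is a global function field. Let $S$ be an $\ell$-Sylow subgroup of the decomposition group of $w$, and apply proposition \ref{fixed} to the function field of $\tX$. A closed fixed point would specialize, at a suitable place of $\bar\kappa$, to a marked point. So $S$ fixes a generic point, and acts on its residual extension $\Omega_1$. This field contains the function field of $\tX_{\bar b}$.

\smallskip
\emph{Step 1: the nodes.} Over the valuation ring of $w$, the cover defined by $\chi$ has local equations $y^p-a^{p-1}y=f_i$. The forms $d\bar f_i$ glue to a nonzero form $\eta\in H^0(Y_{\bar b},\Omega^1)\otimes\bar\kappa$. The map $\bar u\mapsto\eta$ is injective and $p$-linear, so the line spanned by $\eta$ is not defined over $k$.

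This model is normal, because its special fibre $y^p=\bar f_i$ is reduced. The special fibre is singular exactly over the zeros of $\eta$. By (a) the stable model maps to this model. By Zariski's main theorem, the map is an isomorphism at each point of the component over $Y_{\bar b}$ which is not a node. Hence the zeros of $\eta$ lie under nodes. The same holds on every prime-to-$p$ \'etale cover of $\mathcal Y$.

\smallskip
\emph{Step 2: a Kummer class.} Write $\eta=\sum c_i\omega_i$ in a basis defined over $k$, with the $c_i$ in a finite normal extension $\kappa'$ of $\kappa$. Summing over the places $e$ of $\kappa'k$, put
\[\delta=-\sum_e\min_i v_e(c_i).\]
Then $\delta>0$. Choose $n$ with $\ell^n\nmid\delta$. On a suitable \'etale $\ell$-cover of $Y_{\bar b}$ there is a rational form $\omega_0$, defined over $k$, whose divisor is divisible by $\ell^n$. Put $f=\eta/\omega_0$. By step 1 and (c), $\Omega_1$ contains $f^{1/\ell^n}$.

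By lemma \ref{weights} and purity for $R$, the group $D_{\bar b}$ acts on the prime-to-$p$ tower of $X_{\bar b}$ through $\mathrm{Gal}(k/\kappa(b))$. So after a constant field extension of $\kappa'$, which does not change $\delta$, the subgroup of $S$ fixing $\kappa'$ fixes $f$ and $\mu_{\ell^n}$. Let $S'$ be a complement to inertia in this subgroup. It is an $\ell$-Sylow subgroup of $G_{\kappa'}$.

By Kummer theory, $S'$ fixes $(f/f_0)^{1/\ell^n}$ for some $f_0\in\kappa_1^\times$. Here $\kappa_1$ is a finite extension of $\kappa'$ fixed by $S'$, so it has degree prime to $\ell$.

\smallskip
\emph{Step 3: the product formula.} Let $e$ be a place of $\kappa_1$, with uniformizer $t$. Extend it to $\bar\kappa$ so that $S'$ contains an $\ell$-Sylow subgroup $S_e$ of the decomposition group. Apply proposition \ref{fixed} to $S_e$ acting on $\Omega_1$. A closed fixed point would give a marked point. Hence $S_e$ fixes a generic point, and its inertia subgroup acts trivially on the residue field there.

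The valuation of $f/f_0$ at this point is $m=\min_iv_e(c_i)-v_e(f_0)$. Inertia must fix the reduction of the unit $t^{-m/\ell^n}(f/f_0)^{1/\ell^n}$, so $\ell^n$ divides $m$. Summing over the places of $\kappa_1k$, we find that $\ell^n$ divides $[\kappa_1k:\kappa'k]\,\delta$. This contradicts the choice of $n$.
\end{proof}

\subsection{A criterion for geometricity}
Suppose that, over a finite extension of $K$, the section lifts to a level $Y$ of $\tX$, and let $h:Y\to A$ be a morphism to an abelian variety. We get a class $h_*s$ with coefficients in $T_\ell A$. It is unramified on any smooth open subset of the base where $Y\to X$ and $A$ have good reduction. At a closed point of this subset we have:
\begin{equation}\label{value}
\text{$h_*s$ specializes to the Kummer class of $h(\tilde x)$, for every $\ell$-marked $\tilde x$.}
\end{equation}
Indeed the two classes agree on a power of $\varphi$. Restriction to the group it generates is injective, because it has no nonzero invariants in $T_\ell A$.

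A set of closed points of a variety is \emph{Frobenius-dense} if its Frobenius elements are dense in $\pi_1(U)$ for every smooth dense open subset $U$. This property passes to preimages in finite covers. The following criterion is close to Stoll's theorem on finite subschemes \cite{St}.

\begin{prop}\label{criterion}
Let $Z$ be $B$ or an irreducible curve in $B$, and let $\bar Z$ be the closure of a point $\bar z\in\bar B$ over its generic point. Let $W$ be a finite set of closed points of $X_{\bar z}$. Let $\Sigma$ be a Frobenius-dense subset of the image of $\bar Z$ in a finite normal cover of $B$. Assume that every point of $\bar Z$ over $\Sigma$ has an $\ell$-marked point lying over a specialization of $W$. Then $s$ is geometric along $Z$.
\end{prop}
\begin{proof}
For a level $Y$ of $\tX_{\bar z}$, let $j:Y\to J_Y$ be $y\mapsto(2g_Y-2)y-K_Y$. The class $j_*s$ is unramified at $\bar z$. For $y\in Y$, let $\delta_y$ be the difference between its restriction to $\bar z$ and the Kummer class of $j(y)$. It is defined over an open subset $U$ of a finite cover of $Z$. We claim that $\delta_y$ is torsion for some $y$ over $W$.

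Put $T=T_\ell J_Y$, and let $\mathfrak g$ be the Lie algebra of the image of $\pi_1(U)$ in $\mathrm{GL}(T)$. The logarithm of a Frobenius element acts by zero on $H^1(\mathfrak g,T\otimes\Q)$. By weights, it acts invertibly on $\mathfrak g^\vee\otimes T$. So this cohomology group vanishes. A class which is not torsion therefore restricts to a nonzero homomorphism on the kernel $N$ of the representation.

Suppose the claim is false. A group is not a finite union of subgroups of infinite index. So there are $\gamma\in N$ and $n$ such that $\delta_y(\gamma)\notin\ell^nT$ for all $y$ over $W$. Choose a Frobenius element $F$ close to $\gamma$ and coming from $\Sigma$. Then $\delta_y(F)\notin(F-1)T$ for all these $y$, contrary to \eqref{value}.

The condition that $\delta_y$ be torsion is preserved by the transition maps. By compactness, some $\tilde y\in\tX_{\bar z}$ satisfies it at every level. By the Mordell--Weil theorem, two such points have torsion difference at every level, so they are equal by proposition \ref{separate}. The condition is stable under $D_{\bar z}$, which therefore fixes $\tilde y$.
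\end{proof}

\begin{lem}\label{boxall}
Let $h:\mathcal Y\to\mathcal A$ be a morphism from a nonconstant family of curves to an abelian scheme, over an irreducible variety $U$ over a finite field. Assume $h$ is generically injective. There are a finite set $W$ in the geometric generic fibre of $\mathcal Y$ and a Frobenius-dense set $\Sigma\subset U$ such that, over $\Sigma$, every $k$-point $x$ with $h(x)$ of $p$-power order is a specialization of a point of $W$.
\end{lem}
\begin{proof}
Let $C$ be the image of $h$. After dividing by a finite subgroup and shrinking $U$, we may assume that no nonzero point of order $p$ stabilizes a fibre $C_b$, and that the $p$-rank of $\mathcal A$ is constant. Let $W$ be the set of points of the geometric generic fibre with torsion image. It is finite by (f).

Let $u\in C_b(k)$ have $p$-power order. The points of $\mathcal A_b[2p](k)$ generate an extension $k_1$ of $\kappa(b)$ of bounded degree. If $u$ is not rational over $k_1$, Boxall's lemma \cite{Bo} says that it has a conjugate $u+t$ with $t$ of order $p$. Then $u$ lies in $C_b\cap(C_b-t)$, which is defined over $k_1$ and has bounded cardinality. In both cases, $u$ is rational over the extension of $\kappa(b)$ of some fixed degree $m$.

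The order of $u$ therefore divides $\det(1-F_b^m)$, computed on the \'etale $p$-adic Tate module. This determinant is nonzero at Frobenius elements. So every nonempty open subset of the fundamental group contains one on which its valuation is a constant $e$. Outside a proper closed subset of $U$, the locus $p^eh=0$ is the closure of $W$. We conclude by Chebotarev's theorem.
\end{proof}

\subsection{Curves along which the section is geometric}

\begin{prop}\label{curves}
Every closed point $b\in B$ lies on an irreducible curve $Z$ along which $s$ is geometric. Assume moreover that $s$ induces a section of $\pi_1(\X)\to\pi_1(B)$ and is geometric along a curve $Z_0$ which is smooth at $b$. Then one can choose $Z\ne Z_0$.
\end{prop}
\begin{proof}
Choose $\bar b$ over $b$ and an $\ell$-marked point $\tilde x$. In the second case, we take for $\tilde x$ the specialization of the fixed point $\tilde y_0$ along $Z_0$.

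Let $\mathcal C\to\X_2$ be the family of \S\ref{KP} over the strict localization at $\bar b$, and let $x_2$ be the image of $\tilde x$. The curve $\mathcal C_{x_2}$ has a deformation along $X_2$. In the second case it has another one along $\tilde y_0$, which is nonconstant because it dominates the restriction of $\X$ to $Z_0$.

By lemmas \ref{traceless} and \ref{prym}, we can apply proposition \ref{drop} to these deformations. We take for $A$ the whole Prym variety in the first case, and the specialization of its maximal traceless subvariety along $\tilde y_0$ in the second. We get a cover $Y\to\mathcal C_{x_2}$ and a line bundle $L$ on it.

These extend to a family over a connected finite \'etale cover $\X_3$ of $\X_2$. We map $\tX_{\bar b}$ to $\X_3$ so that the fibre at the image of $\tilde x$ is $(Y,L)$. Everything descends to an \'etale neighbourhood $B_1$ of $b$. The locus $H\subset\X_3$ where $L$ is not ordinary is closed. It contains the image of $\tilde x$, but not the whole fibre over $\bar b$. After shrinking $B_1$, it is finite over $B_1$.

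Let $V$ be the lisse $\overline{\Q}_\ell$-sheaf on $\X_3$ given by the first cohomology of the rank one local system attached to $L$. For a suitable $p$-adic valuation of $\overline{\Q}$, its slopes are nonnegative. The multiplicity of the slope $0$ is $g_Y-1$ outside $H$, and is smaller on $H$.

Over a finite extension $K'$ of $K$, the section lifts to $\X_3$ and the representation $s^*V$ has pro-$\ell$ image. We may assume that $K'$ is the function field of a smooth alteration $B'$ of $B_1$ \cite{dJ}. By lemma \ref{weights} and purity, $s^*V$ is lisse on $B'$. In the second case we simply take for $B'$ a finite \'etale cover of $B_1$ over which the section lifts.

Consider any $\ell$-marked point, with image $x\in\X_3$, whose valuation $v$ has centre $c\in B'$. A power of $\varphi$ lies in the decomposition group of $c$, and $s$ maps it to that of $x$. Taking $\ell$-adic logarithms, we see that the Frobenius eigenvalues of $(s^*V)_c$ and $V_x$, over a common finite field, agree up to roots of unity.

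By theorem \ref{marked}, this applies to every closed point $c$ at which $B'\to B_1$ is quasi-finite. So $s^*V$ has algebraic eigenvalues on a dense open subset, hence everywhere by L.~Lafforgue's theorem. By Kedlaya's theorem \cite{Ke2}, there is an overconvergent $F$-isocrystal on $B'$ with the same eigenvalues. Its slopes are nonnegative.

Let $D\subset B'$ be the closed subset where the slope $0$ has multiplicity less than $g_Y-1$. It contains the centre of the valuation attached to $\tilde x$. Either $D=B'$ or lemma \ref{jump} applies. In both cases $D$ contains a curve $Z'$ whose image in $B$ is dense in a curve $Z$ through $b$.

Over all but finitely many points of $Z'$, every marked point maps to $H$. So $s$ is geometric along $Z$ by proposition \ref{criterion}.

In the second case, $\tilde y_0$ does not map to $H$. The unique branch of $Z_0$ through the centre is therefore not contained in $D$. Applying lemma \ref{jump} to the identity of $B'$, we may take $Z'$ through this centre, and then $Z\ne Z_0$.
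\end{proof}

\begin{thm}\label{local}
The section $s$ induces a section of $\pi_1(\X)\to\pi_1(B)$. At each closed point $b$ this section comes from a unique point $x_b\in X_b(\kappa(b))$, and it is geometric along some curve through $b$.
\end{thm}
\begin{proof}
The last assertion is proposition \ref{curves}. It shows that every closed point of $\bar B$ has a point which is $\ell$-marked for all $\ell$ at once.

By purity, the first assertion says that for every curve $Z\subset B$ the inertia group of $\bar z$ acts trivially on $\tX_{\bar z}$. Suppose an inertia element $\tau$ induces $\sigma\ne1$ on a Galois level $Y$. We may assume that an odd prime other than $p$ divides the degree of $Y$, so that $Y$ is not hyperelliptic. Then the map $h:Y\to J_Y$, $y\mapsto y-\sigma y$, is injective.

Let $K'/K$ be a finite normal extension over which $Y$ lifts with good reduction and $s$ lifts to it. By lemma \ref{weights}, $D_{\bar z}\cap G_{K'}$ acts on the pro-$\ell$ tower of $Y$ through the residual Galois group. This action therefore commutes with $\tau$. So $h_*s$ vanishes along $\bar z$, for every $\ell$.

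By \eqref{value}, at almost all closed points of $\bar Z$, a point which is marked for all $\ell$ has image of $p$-power order under $h$. Lemma \ref{boxall} and proposition \ref{criterion} show that $s$ is geometric along $Z$. But then inertia acts trivially, a contradiction.

Finally, by proposition \ref{curves}, a positive power of $s(F_b)$ fixes a closed point of $\tX_{\bar b}$. It fixes only one, because distinct points do not have commensurable decomposition groups \cite[\S2]{Tam1}. Hence $s(F_b)$ fixes this point, and its image $x_b$ is rational.
\end{proof}

\subsection{The section conjecture}
The Tate conjecture for divisors on $\X$ states that, for every $\ell\neq p$, the classes of divisors span the Galois invariants of $H^2(\X_k,\Q_\ell(1))$.

\begin{thm}\label{main}
If $\X$ satisfies the Tate conjecture for divisors, every Galois section of $X$ comes from a unique point of $X(K^{\perf})$.
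\end{thm}
\begin{proof}
Two points with the same section give two points of $\tX$ fixed by $G_K$. Their difference has trivial Kummer class at every level, so it is torsion. They are equal by proposition \ref{separate}.

Let $J$ be the Jacobian of $X$, and let $j(x)=(2g-2)x-K_X$. By weights, $H^1(B,V_\ell J)$ injects into $H^1(B_k,V_\ell J)$, which is a Galois-equivariant direct summand of $H^2(\X_k,\Q_\ell(1))$. By hypothesis, $j_*s$ is therefore the Kummer class of some $P_\ell\in J(K)\otimes\Q_\ell$. We show that $P_\ell$ is rational and independent of $\ell$.

Shrink $B$ so that the $p$-rank of $J$ is constant. Specialization is then injective on torsion points. Suppose $Q\in J(K)$ is torsion on every curve along which $s$ is geometric. Let $Z_0$ be such a curve, and let $m$ be the order of $Q$ on it. By proposition \ref{curves}, infinitely many other such curves meet $Z_0$. The order of $Q$ on each of them is also $m$, so $mQ=0$.

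Since $J(K)$ is finitely generated, there are therefore finitely many such curves $Z_i$ for which the map
\[J(K)\otimes\Q\to\bigoplus_iJ(\kappa(Z_i)^{\perf})\otimes\Q\]
is injective. Let $y_i$ be the point defining $s$ along $Z_i$. The image of $P_\ell$ is $(j(y_i))_i$, which is rational and does not depend on $\ell$. Hence all the $P_\ell$ equal a single $P\in J(K)\otimes\Q$.

The torsion subgroup of $H^1(K,T_\ell J)$ is $J(K)[\ell^\infty]$. So for a sufficiently divisible integer $n$, the morphism $h=nj-nP$ satisfies $h_*s=0$ for every $\ell$. It is generically injective, because no nonzero translation preserves $X$ in its Jacobian. By \eqref{value}, $h(x_b)$ has $p$-power order for every closed point $b$. Lemma \ref{boxall} and proposition \ref{criterion}, with $Z=B$, show that $G_K$ fixes a closed point of $\tX$. Its image in $X(K^{\perf})$ defines $s$.
\end{proof}

\begin{rem}
The proof of theorem \ref{marked} is local at $b$, and it has no analogue over a base of dimension one. Indeed, let $X$ have good reduction $X_0$ over $F=\F_q((t))$. Let $E$ be the fixed field of a lift of Frobenius in the absolute Galois group of $\F_q(X_0)$. By Hensel's lemma, $X$ has a point over $E((t))$. The map $G_{E((t))}\to G_F$ is surjective with pro-$p$ kernel, and it splits because $G_F$ has $p$-cohomological dimension one. So $X$ has a Galois section even when $X_0(\F_q)$ is empty.
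\end{rem}

\end{document}
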